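\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sa}{\mathsf a}
\newcommand{\SL}{\operatorname{SL}_2}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
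\newcommand{\lip}[1]{\lVert #1\rVert_{\mathrm{Lip}}}
\newcommand{\tn}[1]{\lVert #1\rVert_{\R/\Z}}
\newcommand{\ms}[2]{\langle #1,#2\rangle}

\title[Indivisibility of modular $L$-values]{Indivisibility of modular $L$-values in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11R23, 11F72, 37A17}

\begin{document}
\begin{abstract}
Fix a newform of weight two and any odd prime $p$. We prove that for a set of primes $\ell$ of density one, no non-zero algebraic central value of a twist of $p$-power conductor is divisible by a prime above $\ell$. For every $\ell\neq p$ we show that the $\ell$-adic valuations of these values are bounded. The proof rests on a study of the joint distribution modulo one of modular symbols with denominator $p^n$.
\end{abstract}
\maketitle

\section{Introduction}
Let $f=\sum a_me(mz)$ be a newform of weight 2, of any level and nebentypus, with coefficient field $K_f$. Here $e(z)=\exp(2\pi iz)$. By results of Manin and Shimura \cite{manin,shimura} we may fix periods $\Omega^\pm\in\C^\times$ such that the modular symbols
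$$[x]^\pm=\frac{2\pi i}{\Omega^\pm}\left(\int_{i\infty}^xf(z)dz\pm\int_{i\infty}^{-x}f(z)dz\right),\qquad x\in\Q,$$
are integers of $K_f$. Fix an odd prime $p$. For a Dirichlet character $\chi$ of conductor $q=p^n$ with $\chi(-1)=\pm1$ we get an algebraic integer
\begin{equation}\label{birch}
\Lalg(f,\chi)=\frac{2\tau(\bar\chi)L(f,\chi,1)}{\Omega^\pm}=\sum_{a\bmod q}\bar\chi(a)[a/q]^\pm .
\end{equation}
Rohrlich's theorem \cite{rohrlich} is that only finitely many of these numbers vanish. Our question is which primes divide them. For an elliptic curve, the Birch and Swinnerton-Dyer conjecture relates this to the primes occurring in the Tate--Shafarevich groups along the cyclotomic $\Z_p$-extension.

For Dirichlet $L$-functions the answer is classical. Washington \cite{washington} showed that a prime $\ell\ne p$ divides only finitely many of the corresponding values, so that the $\ell$-part of the class number is bounded in the tower. Horie \cite{horie} showed that for a set of $\ell$ of density one the $\ell$-class group of the tower is trivial. For modular forms there is an anticyclotomic analogue, due to Vatsal \cite{vatsal}, and there are results for twists of varying tame conductor \cite{ashstevens,leesun}. The cyclotomic problem was related to the generation of homology by Sun and by Kim and Sun \cite{kimsun}. Recently He and Yan \cite{heyan} solved it for $p=2$ and $p=3$, using the congruence subgroup property. For $p\geq5$ their results are conditional on a conjecture about the \emph{joint} behaviour of the $(p-1)/2$ cusps $\xi a/q$, where $\xi$ runs through the roots of unity in $\Z_p$ up to sign.

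The main result of this paper is unconditional and holds for every odd $p$.

\begin{introtheorem}\label{density}
There is a set of primes $\ell$ of natural density one such that, for all characters $\chi$ of $p$-power conductor with $L(f,\chi,1)\neq0$, the number $\Lalg(f,\chi)$ is a unit at every prime above $\ell$.
\end{introtheorem}

This is a consequence of the following more precise statement.

\begin{introtheorem}\label{precise}
For every $r\geq1$ there are positive integers $B$ and $n_0$ with the following property. Let $n\geq n_0$, let $\ell\neq p$ be a prime, and let $v$ be a valuation of $\overline\Q$ above $\ell$.
\begin{enumerate}
\item[(i)] If $\ell^{p-1}\not\equiv1\pmod{p^{r+1}}$, then $v(\Lalg(f,\chi))\leq v(B)$ for every $\chi$ of conductor $p^n$.
\item[(ii)] With no condition on $\ell$, this inequality holds for at least one $\chi$ of conductor $p^n$ with any prescribed restriction to $\mu_{p-1}\subset\Z_p^\times$.
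\end{enumerate}
\end{introtheorem}

Each $\ell\neq p$ satisfies the condition in (i) for some $r$. Hence the $\ell$-adic valuations of the non-zero values (\ref{birch}) are bounded for \emph{every} $\ell\neq p$. The method does not determine the exceptional primes, so the full conjecture of \cite{heyan} remains open. Nor does it show that the $\mu$-invariant at $\ell=p$ vanishes.

Behind these theorems lies a result on the distribution of modular symbols. Let $\cH$ be the space of real parts of the differentials $g(z)dz$, $g\in S_2(\G_1(N))$. We give it the $L^2$-norm with respect to the hyperbolic probability measure, and put
$$\ms{x}{\omega}=\int_x^{i\infty}\omega,\qquad x\in\Q/\Z,\quad\omega\in\cH.$$
Fix $\xi_1,\dots,\xi_k\in\Z_p^\times$, algebraic over $\Q$, with $\xi_i/\xi_j\notin\Q$ for $i\neq j$. Fix also $m_0\geq1$ and $a_0\in\Z_p^\times$, and for $q=p^n$ let
$$\cA=\{a\in\Z/q\Z:\ a\equiv a_0\bmod p^{m_0}\}.$$
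For $b\in\Z_p$ we regard $b/q$ as an element of $\Q_p/\Z_p\subset\Q/\Z$.

\begin{introtheorem}\label{nonconstant}
There are $t_0>0$ and $n_0$ such that if $n\geq n_0$ and $0<\max_i\lVert\omega_i\rVert\leq t_0$, then the function
$$a\mapsto\sum_{i=1}^k\ms{\xi_ia/q}{\omega_i}\pmod 1$$
is not constant on $\cA$.
\end{introtheorem}

The point is that $t_0$ does not depend on $n$. A typical modular symbol has size $\lVert\omega\rVert\sqrt{\log q}$, so no argument by size, and no central limit theorem, reaches this range. By duality we obtain the joint generation of homology, which is the subject of a conjecture of Sun (see \cite[\S1.4]{heyan}), up to bounded index.

\begin{introtheorem}\label{homology}
Assume $m_0\geq\ord_pN$. For large $n$ the tuples of paths $(\{\xi_ia/q,\xi_ia'/q\})_{i\le k}$, with $a,a'\in\cA$, generate a subgroup of $H_1(X_1(N),\Z)^k$ whose index is finite and bounded independently of $n$.
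\end{introtheorem}

The Gaussian laws of Risager \cite{risager} and of Petridis and Risager \cite{petridisrisager} come from differentiating, at $\omega=0$, the family of characters $\gamma\mapsto e(\int_z^{\gamma z}\omega)$. We use the same family at a small but fixed $\omega$. We cut the geodesic from $\xi_ia/q$ to $i\infty$ into two ends and a middle part of length $2\varepsilon\log q$. Such a cut is also used by Kim and Lee \cite{kimlee} in their proof of the Gaussian law for one symbol with a fixed denominator. In their problem the middle part is negligible. In ours it is not, and it supplies the contradiction. If the function in Theorem~\ref{nonconstant} were constant, the exponential sum formed with the $2k$ ends would have the same modulus as the one formed with the $k$ middle parts. We show that the second is larger than the first.

The lower bound for the middle parts comes from the twisted Laplacian (Section~\ref{laplacian}) and the following theorem. Let $X=\G_1(N)\backslash\SL(\R)$, with Haar probability measure $\mu$, and let $z(b)\in X$ be the upward unit vector at $(b+i)/q$.

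\begin{introtheorem}\label{midpoints}
There is $\delta>0$ such that for all bounded Lipschitz functions $F$ on $X^k$,
$$\frac1{\#\cA}\sum_{a\in\cA}F(z(\xi_1a),\dots,z(\xi_ka))=\int_{X^k}F\,d\mu^k+O(\lip{F}q^{-\delta}).$$
\end{introtheorem}

For $k=2$ this is a case, with power saving, of the unipotent mixing problem of Blomer and Michel \cite{blomermichel}. We deduce it in Sections~\ref{horocycles} and~\ref{rational} from the effective Ratner theorem of Lindenstrauss, Mohammadi and Wang \cite{lmw}, which is the one deep external input.

The upper bound for the ends is prepared in Section~\ref{multilinear}. Each end is almost invariant under a unipotent group acting on $a$. Suitable elements of these groups generate a nilpotent group modulo $p^n$. This allows us to eliminate all ends but one with a bounded number of applications of Cauchy's inequality. Theorems~\ref{nonconstant} and~\ref{homology} are proved in Section~\ref{modone}, and Theorems~\ref{density} and~\ref{precise} in Section~\ref{lvalues}.

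\section{The twisted Laplacian}\label{laplacian}
In proving Theorems~\ref{nonconstant} and~\ref{midpoints} we may replace $N$ by a multiple. We therefore assume that $N\geq5$ and $p^{m_0}\mid N$. Put $G=\SL(\R)$, $\G=\G_1(N)$ and
$$\su(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \sv(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad \sa(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.$$
Thus $z(b)=\G\su(b/q)\sa(1/q)$. For $h\in N\Z$ we have
\begin{equation}\label{moves}
z(b+h)=z(b)\su(h),\qquad z\left(\frac{b}{1+hb}\right)=z(b)\sv(h).
\end{equation}
The first identity is clear. For the second, take integers $b,b'$ with $b'(1+hb)\equiv b\bmod q$ and note that
$$\begin{pmatrix}1&b\\0&q\end{pmatrix}\sv(h)\begin{pmatrix}1&b'\\0&q\end{pmatrix}^{-1}=\begin{pmatrix}1+hb&(b-b'(1+hb))/q\\qh&1-hb'\end{pmatrix}\in\G .$$

We write $\E_a$ for the average over $\cA$, and always take $n$ large. The letters $c,C$ denote positive constants which may change from line to line. They, and all implied constants, may depend on $p$, $N$, the $\xi_i$ and the number of factors under consideration.

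Fix a left invariant Riemannian metric on $G$. We let $\lip F$ be the sum of the supremum and the Lipschitz constant of $F$. Right translation by $g$ multiplies this norm by $O(\lVert g\rVert^2)$. For $0<\rho<1/2$ let $X(\rho)$ be a ball of radius $C\log(1/\rho)$ about a fixed point, with $\mu(X\setminus X(\rho))\leq\rho$. It has injectivity radius $\gg\rho^C$, and is covered by $O(\rho^{-C}\beta^{-3})$ balls of any radius $\beta\le1$. The horocycle flow mixes at a polynomial rate \cite{ratnermixing}:
\begin{equation}\label{mixing}
\int_XF(z\su(s))\overline{F(z)}\,d\mu(z)=|\mu(F)|^2+O(\lip F^2(1+|s|)^{-c}).
\end{equation}

For $\omega\in\cH$ put
$$\Phi(g)=\Phi_\omega(g)=e\left(\int_{gi}^{i\infty}\omega\right),\qquad g\in G.$$
Since $\cH$ is a finite dimensional space of cusp forms, the pointwise norm of $\omega$ is $O(\lVert\omega\rVert)$. Hence $\lip\Phi\ll1$ if $\lVert\omega\rVert\leq1$. We have $\Phi(\gamma g)=\vartheta(\gamma)\Phi(g)$ for a unitary character $\vartheta$ of $\G$ which is trivial on $\su(1)$. Let $\pi$ be the representation of $G$ by right translation on $L^2(\G\backslash G,\vartheta)$. The vector $\Phi$ is spherical, so $\ms{\pi(g)\Phi}{\Phi}$ depends only on $d=\dist(i,gi)$. We denote it by $m_\omega(d)$.

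\begin{lemma}\label{coefficient}
There are $0<c_1<1<C_1$ such that for $\lVert\omega\rVert\leq c_1$ and $d\geq0$,
$$m_\omega(d)\geq\tfrac12e^{-C_1\lVert\omega\rVert^2d}-C_1e^{-d/4},\qquad |m_\omega(d)|\leq C_1e^{-c_1\lVert\omega\rVert^2d}.$$
\end{lemma}
\begin{proof}
We first bound the spectrum of the twisted Laplacian from below (compare \cite{phillipssarnak}). After conjugation by $\Phi$, its quadratic form is $\lVert dF-2\pi iF\omega\rVert^2$, for $F$ a function on $\G\backslash\HH$. Write $F=F_0+F_1$, with $F_0$ constant and $F_1$ of mean zero, so that $\lVert dF_1\rVert\gg\lVert F_1\rVert$. Harmonic cusp forms are orthogonal to exact forms, and $\lVert2\pi F_1\omega\rVert\leq\frac12\lVert dF_1\rVert$ when $\omega$ is small. Therefore
$$\lVert dF-2\pi iF\omega\rVert\geq\tfrac12\left(\lVert dF_1\rVert^2+4\pi^2|F_0|^2\lVert\omega\rVert^2\right)^{1/2}\gg\lVert\omega\rVert\lVert F\rVert.$$
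So the spectral measure $\mathfrak n$ of $\Phi$ is supported in $[c\lVert\omega\rVert^2,\infty)$. It is a probability measure with mean $4\pi^2\lVert\omega\rVert^2$, so at least half of its mass lies in $[0,8\pi^2\lVert\omega\rVert^2]$.

Now $m_\omega=\int\varphi_\lambda\,d\mathfrak n(\lambda)$, where for $\lambda=s(1-s)$
$$\varphi_\lambda(d)=\frac1{2\pi}\int_0^{2\pi}(\cosh d+\sinh d\cos\theta)^{-s}d\theta.$$
For $\lambda\geq1/4$ we have $|\varphi_\lambda(d)|\leq\varphi_{1/4}(d)\ll e^{-d/4}$. For $\lambda<1/4$ take $s<1/2$, so that $\lambda\leq s\leq2\lambda$. Then $e^{-sd}\leq\varphi_\lambda(d)\leq\varphi_{1/4}(d)^{2s}\ll e^{-sd/2}$, where the middle step is H\"older's inequality. Both claims follow.
\end{proof}

\section{Products of closed horocycles}\label{horocycles}
A probability measure $\nu$ on $X^r$ is called \emph{$\eta$-equidistributed} if $|\nu(F)-\mu^r(F)|\leq\eta\lip F$ for all bounded Lipschitz $F$.

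\begin{lemma}\label{tests}
The measure $\nu$ is $O(\eta^c)$-equidistributed in each of the following cases.
\begin{enumerate}
\item[(i)] $|\nu(F)-\mu^r(F)|\leq\eta$ whenever $F=F_1\otimes\dots\otimes F_r$ and each $F_j$ either equals $1$ or is real with $\mu(F_j)=0$ and $\lip{F_j}\leq1$.
\item[(ii)] $|\nu(F)-\mu^r(F)|\leq\eta\,\mathcal S(F)$ for all $F\in C_c^\infty(X^r)$, where $\mathcal S$ is a fixed Sobolev norm.
\end{enumerate}
\end{lemma}
\begin{proof}
Use a smooth partition of unity on $X(\rho)$ at scale $\rho^C$. In both cases the hypothesis applies, with error $O(\eta\rho^{-C})$, to products of its members. So $\nu$ has mass $O(\rho+\eta\rho^{-C})$ outside the region covered. Inside that region, a function with $\lip F\leq1$ is within $O(\rho)$ of a combination of $O(\rho^{-C})$ such products. Take $\rho$ to be a small power of $\eta$.
\end{proof}

The next proposition reduces any number of factors to two. It is a quantitative form of Ratner's shearing argument \cite{ratnerjoinings}. A general effective theorem for products of copies of $\SL$ is sketched in \cite{lmy}. We do not use it.

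\begin{prop}\label{pairwise}
Let $\nu$ be a probability measure on $X^r$, $r\geq2$, invariant under the diagonal action of $\su(\R)$. If all projections of $\nu$ to two factors are $\eta$-equidistributed, then $\nu$ is $O(\eta^c)$-equidistributed.
\end{prop}
\begin{proof}
By induction we may assume that $r\geq3$ and, after changing $\eta$, that all projections to $m=r-1$ factors are $\eta$-equidistributed. Let $F_1,\dots,F_r$ be real, of mean zero, with $\lip{F_j}\leq1$. Suppose that
$$|\nu(F_1\otimes\dots\otimes F_r)|\geq\rho,\qquad\eta\leq\rho^{K_4},$$
with $\rho$ sufficiently small. By Lemma~\ref{tests} it suffices to reach a contradiction for some constant $K_4$. Put
$$\Lambda=\lceil\rho^{-K_1}\rceil,\qquad W=\Lambda^{K_2},\qquad T_i=\Lambda^{K_3+i}\quad(0\leq i\leq I).$$
The integers $K_1,K_2,K_3,I,K_4$ are chosen in this order, each large in terms of the preceding ones. We write points of $X^r$ as $(z,w)\in X^m\times X$, and put $g=F_1\otimes\dots\otimes F_m$. We regard $g_z(t)=g(z\su(t))$ and $h_w(t)=F_r(w\su(t))$ as vectors in $L^2([0,W],dt/W)$. For $s\in\R^m$ we let $z\su(s)=(z_j\su(s_j))_j$.

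\emph{Step 1: a set of persistent correlation.} Call $z$ \emph{good} if
$$|\ms{g_z}{g_{z\su(s)}}|\leq\rho^2/64\qquad\text{whenever }\Lambda^{1/2}\leq|s|_\infty\leq\Lambda^5.$$
For fixed $s$ this inner product is the average over $[0,W]$ of the translates of a product function. By (\ref{mixing}) it has mean $O(\Lambda^{-c})$ and variance $O(\Lambda^CW^{-c})$ with respect to $\mu^m$. Replacing $\mu^m$ by $\nu$ changes the mean square deviation by $O(\eta W^C)$. We apply Chebyshev's inequality at each point of a $\rho^3$-net of values of $s$. This shows that $z$ is good outside a set of $\nu$-measure $\rho/4$.

By invariance, $|\ms{g_z}{h_w}|$ has $\nu$-mean at least $\rho$. Hence
$$\cC=\{(z,w):\ z\text{ is good},\ |\ms{g_z}{h_w}|\geq\rho/2\}$$
has $\nu(\cC)\geq\rho/4$. Let $\cC^*$ be the set of points whose orbit lies in $\cC$ for a proportion at least $\rho/8$ of the times in $[0,T]$, for \emph{every} $T>0$. The maximal ergodic theorem, applied to $\rho/8-1_{\cC}$, gives $\nu(\cC\setminus\cC^*)\leq\rho/8$. So $\nu(\cC^*)\geq\rho/8$.

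Outside a set of $\nu$-measure $\rho/16$, the point $z$ lies in one of $O(\rho^{-C})$ charts
$$z_j=z_j^\circ\,\sv(x_j)\sa(e^{y_j})\su(b_j),\qquad|x_j|,|y_j|,|b_j|\leq1,$$
and $w$ lies in one of $O(\rho^{-C}T_I^{30})$ balls of radius $T_I^{-10}$. Fix a chart and a ball. Divide the chart into \emph{$i$-boxes}, using a grid of mesh $T_i^{-2}$ in each $x_j$ and $T_i^{-1}$ in each $y_j$. A box is \emph{occupied} if it contains a point $z$ with $(z,w)\in\cC^*$ for some $w$ in the ball.

\emph{Step 2: an $i$-box contains $O(\rho^{-3})$ occupied $(i+1)$-boxes.} Put $T=T_i$, where $i<I$. If the claim fails, we find $J=\lceil2^{10}\rho^{-3}\rceil$ points $(z^l,w^l)\in\cC^*$, with the $w^l$ in the ball and the $z^l$ in pairwise non-adjacent $(i+1)$-boxes of one $i$-box. Let $z^0$ be a corner of the $i$-box with all $b_j=0$. In each coordinate we have $z^l=z^0\sv(x)\sa(e^y)\su(b)$ with $x\ll T^{-2}$, $y\ll T^{-1}$ and $|b|\leq1$. From
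$$\sv(x)\su(t)=\su\left(\frac t{1+xt}\right)\begin{pmatrix}(1+xt)^{-1}&0\\x&1+xt\end{pmatrix}$$
we obtain, for $0\leq\tau\leq\Lambda^2T$ and $|t|\leq2W$,
\begin{equation}\label{shear}
z^l\su(\tau+t)=z^0\su(\tau+t+s^l(\tau))\,(1+O(W^2/T)),
\end{equation}
where $s^l(\tau)=b+y\tau-x\tau^2\ll\Lambda^4$ in each coordinate.

For $l\neq l'$ some coordinate of $s^l-s^{l'}$, viewed as a polynomial in $\tau/\Lambda^2T$, has a coefficient $\gg\Lambda$. Hence $|s^l(\tau)-s^{l'}(\tau)|_\infty\geq\Lambda^{1/2}$ outside a proportion $O(\Lambda^{-1/4})$ of the times $\tau$. Since $J^2\Lambda^{-1/4}$ is much smaller than $\rho$, there is a $\tau$ at which this holds for all pairs, and at which $(z^l,w^l)\su(\tau)\in\cC$ for $J'\geq\rho J/16$ of the indices.

For these indices put $e_l=g_{z^l\su(\tau)}$. Goodness and (\ref{shear}) give $|\ms{e_l}{e_{l'}}|\leq\rho^2/32$ for $l\neq l'$. The ball is so small that $|\ms{e_l}{h_{w^1\su(\tau)}}|\geq\rho/4$ for all of them. With suitable signs,
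$$J'\rho/4\leq\Big\lVert\sum_l\pm e_l\Big\rVert\leq(J'+J'^2\rho^2/32)^{1/2}.$$
Thus $J'\leq32\rho^{-2}$, which contradicts $J'\geq64\rho^{-2}$.

\emph{Step 3: counting.} By Step 2 there are $O(T_0^{3m}\Lambda^I)$ occupied $I$-boxes. The pair $(z_1,w)$ is $\eta$-equidistributed. Using a Lipschitz majorant, we see that the set of $(z,w)$ with $z$ in a given $I$-box and $w$ in the ball has $\nu$-measure $O(T_I^{-3}T_I^{-30})$. Summing over boxes, balls and charts gives
$$\rho/16\ll\rho^{-C}T_0^{3m}\Lambda^IT_I^{-3}\leq\rho^{-C}\Lambda^{3mK_3-2I}.$$
This is false for $I$ large.
\end{proof}

For two factors we use the following theorem. Here $G$ acts diagonally on $X_2=(G\times G)/(\G\times\G)$.

\begin{theorem}[{\cite[Theorem 1.1]{lmw}}]\label{LMW}
There are $A,c>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $x_0\in X_2$, let $R$ be large in terms of the injectivity radius at $x_0$, and let $T\geq R^A$. Then either
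$$\Big|\int_0^1F(\sa(T)\su(x)x_0)dx-\int_{X_2}F\Big|\leq\mathcal S(F)R^{-c}\quad\text{for all }F\in C_c^\infty(X_2),$$
or $x_0$ is within distance $R^A(\log T)^A/T$ of a periodic $G$-orbit of volume at most $R$.
\end{theorem}

We say that $\alpha\in\R/\Z$ is \emph{$(Q,y)$-minor} if $\tn{d\alpha}\geq Qy$ for all integers $1\leq d\leq Q$.

\begin{prop}\label{shifted}
Let $0<y<1/3$ and $(\log 1/y)^{4A}\leq Q\leq y^{-1/2}$. Suppose that all differences $\alpha_i-\alpha_j$, $1\leq i<j\leq r$, are $(Q,y)$-minor. Then the law of $(\G\su(x+\alpha_j)\sa(y))_{j\leq r}$, for $x$ uniform in $\R/\Z$, is $O(Q^{-c})$-equidistributed.
\end{prop}
\begin{proof}
For $r=1$ this is the classical equidistribution of long closed horocycles. The law is invariant under $\su(\R)$, so by Proposition~\ref{pairwise} we may take $r=2$, $\alpha_1=0$ and $\alpha_2=\alpha\in[0,1]$. We may also assume that $Q$ is large. Invert all matrices, and apply Theorem~\ref{LMW} with $x_0=(\G,\su(-\alpha)\G)$, $T=1/y$ and $R=Q^{1/(4A+4)}$. In the first alternative Lemma~\ref{tests} finishes the proof.

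In the second alternative there is $g=(1+O(R^A(\log T)^Ay))\,\su(-\alpha)$ such that $\G\cap g\G g^{-1}$ has index $O(R)$ in $\G$. Then $g$ commensurates $\G$, so it is proportional to a primitive integral matrix $\left(\begin{smallmatrix}*&b\\ *&d\end{smallmatrix}\right)$ of some determinant $m\geq1$. The group $\SL(\Z)\cap g\SL(\Z)g^{-1}$ is conjugate to $\G_0(m)$, whence $m\ll R$. Evaluating $g$ at $0$ gives $b/d=-\alpha+O(R^A(\log T)^Ay)$ with $1\leq|d|\ll R$. So $\tn{d\alpha}\ll Q^{1/2}y$, contrary to the hypothesis.
\end{proof}

\section{Rational points on horocycles}\label{rational}
Let $D$ be the degree of $\Q(\xi_1,\dots,\xi_k)$. Suppose that $\beta\neq0$ is a combination of the numbers $\xi_i/\xi_j$ with integer coefficients of size at most $H$. Clearing denominators and taking norms gives Liouville's inequality
\begin{equation}\label{liouville}
\beta\in q\Z_p\quad\Longrightarrow\quad H\gg q^{1/D}.
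\end{equation}

To make an induction possible we prove more than Theorem~\ref{midpoints}. Let $\cB(H)$ be the set of sums $\sum_ih_i/\xi_i$ with $h_i\in\Z$ and $|h_i|\leq H$. A family of pairs $(i_m,b_m)\in\{1,\dots,k\}\times\cB(H)$ is \emph{separated} if $\xi_i(b_m-b_{m'})\notin\Q$ whenever $m\neq m'$ and $i_m=i_{m'}=i$. We call $i_m$ the \emph{type} of the pair.

\begin{prop}\label{separated}
For every $r$ there is $\delta>0$ with the following property. For every separated family of $r$ pairs with $b_m\in\cB(q^\delta)$, the law of $(z(\xi_{i_m}(a+b_m)))_{m\leq r}$, $a\in\cA$, is $O(q^{-\delta})$-equidistributed.
\end{prop}
\begin{proof}
By Lemma~\ref{tests} it is enough to bound
\begin{equation}\label{tobound}
\E_a\prod_mF_m(z(\xi_{i_m}(a+b_m)))
\end{equation}
by $O(q^{-c})$ when the $F_m$ are real, of mean zero, and $\lip{F_m}\leq1$. We use induction on the number of types which occur, for all $r$ at once.

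Suppose that there is a single type $i$. Put $\alpha_m=\xi_ib_m/q$ and
$$\phi(x)=\prod_mF_m(\su(x+\alpha_m)\sa(1/q)).$$
If $\delta\leq1/(3D)$, then by (\ref{liouville}) the differences of the $\alpha_m$ are $(q^{1/(3D)},1/q)$-minor. In the integral defining a Fourier coefficient $\hat\phi(l)$, replace $x$ by $x+s/q$ and average over $s\in[0,S]$. Cauchy's inequality, Proposition~\ref{shifted} and (\ref{mixing}) give
$$|\hat\phi(l)|^2\leq\frac1{S}\int_{-S}^S\Big|\int_0^1\phi(x+s/q)\phi(x)dx\Big|ds\ll S^{-c}+S^2q^{-c}.$$
So $\hat\phi(l)\ll q^{-c}$ uniformly in $l\in\Z$. The quantity (\ref{tobound}) is the mean of $\phi$ over a coset of $p^{m_0-n}\Z/\Z$. As $\phi$ has Lipschitz constant $O(q)$, it is within $O(K^{-1/2})$ of its Fej\'er mean of order $Kq$. Only $O(K)$ frequencies of this Fej\'er mean contribute to the mean over the coset. Thus (\ref{tobound}) is $O(K^{-1/2}+Kq^{-c})$, which suffices. This passage from continuous to discrete averages follows \cite{venkatesh}.

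Now suppose that there are several types, and let $j$ be one of them. Write the product in (\ref{tobound}) as $\phi(a)\psi(a)$, where $\phi$ collects the factors of type $j$. We adapt the argument by which Chowla's conjecture implies M\"obius disjointness \cite{sarnak}. Let $H$ be a small power of $q$.

Outside a proportion $O(1/H)$ of the $a$, all the points of type $j$ lie within distance $1$ of $X(1/H)$. Cover the set of such tuples by $O(H^{C_0})$ balls of radius $H^{-3}$, where the integer $C_0$ depends only on $r$ and $X$. By (\ref{moves}), the sequence $\phi(a+h/\xi_j)$, $h\in N\Z\cap[1,H]$, is then within $O(1/H)$ of one of $O(H^{C_0})$ fixed sequences $\beta(h)$ bounded by 1.

Since $\xi_i/\xi_j\notin\Q$ for $i\neq j$, there are at most $r^2$ integers $h$ such that $\xi_i(b_m-b_{m'}+h/\xi_j)\in\Q$ for some $m,m'$ of a common type $i\neq j$. Choose $\mathcal N\subset N\Z\cap[1,H]$, of size $\gg H$, in which no two distinct elements differ by such an integer. Put $J=2C_0$ and consider
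$$\E_a\prod_{l=1}^{2J}\psi(a+h_l/\xi_j),\qquad h_1,\dots,h_{2J}\in\mathcal N.$$
The distinct points occurring here form a separated family with fewer types. If some $h_l$ occurs exactly once, the test function has a factor of mean zero. The induction hypothesis then bounds the average by $O(q^{-\delta_1})$, provided that $q^\delta+H\leq q^{\delta_1}$. Here $\delta_1$ is admissible for families of at most $2Jr$ pairs. The other tuples $(h_l)$ form a proportion $O(H^{-J})$.

Take $H=q^{\delta_1/J}$. Shifting $a$ by $h/\xi_j$ and averaging over $h\in\mathcal N$, we get
\begin{align*}
|\E_a\phi(a)\psi(a)|&\leq\Big(\sum_\beta\E_a\big|\E_{h\in\mathcal N}\,\beta(h)\psi(a+h/\xi_j)\big|^{2J}\Big)^{1/(2J)}+O(H^{-1})\\
&\ll(H^{C_0}H^{-J})^{1/(2J)}=H^{-1/4}.\qedhere
\end{align*}
\end{proof}
The family $(i,0)$, $1\leq i\leq k$, gives Theorem~\ref{midpoints}.

\section{Estimates of multilinear sums}\label{multilinear}
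In this section $\xi_1=1$ and $\kappa=1/(2D)$. We write $\Delta_bA(a)=A(a)\overline{A(a+b)}$. A tuple $(b_1,\dots,b_r)$ in $p^{m_0}\Z_p$ is called \emph{$\sigma$-generic} if every sum $b=\sum\epsilon_jb_j$, with $\epsilon_j\in\{0,\pm1\}$ not all zero, satisfies
\begin{equation}\label{generic}
\tn{db/q}\geq q^{\kappa-1}\qquad\text{for all integers }1\leq d\leq q^\sigma.
\end{equation}

\begin{prop}\label{elimination}
For every $\varepsilon>0$ there are $0<\sigma<\kappa/2$ and $R\geq1$ with the following property. Let $A_i,B_i:\cA\to\C$ be bounded by $1$, and suppose that for all $t\in N\Z$
$$|A_i(a+t/\xi_i)-A_i(a)|\leq|t|q^{-\varepsilon},\qquad\Big|B_i\Big(\frac a{1+t\xi_ia}\Big)-B_i(a)\Big|\leq|t|q^{-\varepsilon}.$$
Then
$$\Big|\E_a\prod_{i=1}^kA_i(a)B_i(a)\Big|^{2^R}\ll_\varepsilon q^{-\sigma}+\max|\E_a\Delta_{b_1}\cdots\Delta_{b_r}A_1(a)|,$$
where the maximum is over $1\leq r\leq R$ and all $\sigma$-generic tuples.
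\end{prop}

The proof is an induction of the kind introduced by Bergelson \cite{bergelson}. The doubling of orders which drives it is a $p$-adic form of the iteration in Shimizu's lemma on Fuchsian groups.

\begin{proof}
Fix a power of two $s\geq\max(4,3/\varepsilon,2/\kappa)$. Put
$$U=p^{\lceil n/(s+2)\rceil},\qquad H=\lfloor U^{1/10}\rfloor.$$
Then $q\mid U^{s+2}$ and $q/U^{s+1}\asymp U\asymp q^{1/(s+2)}$.

For column vectors put $[w,x]=w_1x_2-w_2x_1$. Let $g_{\theta,w}(t)$ be the unipotent map $x\mapsto x+t\theta[w,x]w$. For the standard basis $e_1,e_2$ we have $g_{\theta,e_1}(t)=\su(t\theta)$ and $g_{\theta,e_2}(t)=\sv(-t\theta)$. For $\gamma$ of determinant one,
\begin{equation}\label{conj}
\gamma^{-1}g_{\theta,w}(t)\gamma=g_{\theta,\gamma^{-1}w}(t).
\end{equation}
Matrices in $\SL(\Z_p)$ which are congruent to $1$ modulo $U$ permute $\cA$ by M\"obius transformations. This action depends only on their reduction modulo $q$. A function $\phi$ on $\cA$, bounded by 1, is said to have the \emph{label} $(\theta,w)$ if
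$$\phi(g_{\theta,w}(Uh)a)=\phi(a)+O(q^{-\varepsilon/2})\qquad(a\in\cA,\ h\in\Z,\ |h|\leq H).$$
So $A_i$ has the label $(N/\xi_i,e_1)$, and $B_i$ has the label $(-N\xi_i,e_2)$.

Let $\phi$ have the label $(\theta,w)$ and let $|\psi|\leq1$. Averaging over the shifts $g_{\theta,w}(Uh)$ and applying Cauchy's inequality gives
\begin{equation}\label{cauchy}
|\E_a\phi(a)\psi(a)|^2\leq\E_h\big|\E_a\psi(a)\overline{\psi(g_{\theta,w}(Uh)a)}\big|+O(q^{-\varepsilon/2}).
\end{equation}
Here $h$ is distributed as the difference of two independent uniform integers in $[1,H]$. We call this step the \emph{removal} of the label $(\theta,w)$.

\emph{Bookkeeping.} Each removal uses a new variable $h$. We record the vectors $w$ as elements of $\mathcal R^2$, where $\mathcal R=\Z_p[h_1,h_2,\dots][\varpi]$ and the variable $\varpi$ stands for $U$. The sequence of removals is then independent of $n$. Let $\ord$ be the $\varpi$-adic order on $\mathcal R$. All our vectors are non-zero modulo $\varpi$. For such vectors put $\dep(w,w')=\ord[w,w']$. The identity $[w,w'']w'=[w',w'']w+[w,w']w''$ shows that
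$$\dep(w,w'')\geq\min(\dep(w,w'),\dep(w',w'')).$$
So $\dep\geq j$ is an equivalence relation. We call its classes \emph{$j$-balls}.

When $(\theta,w)$ is removed, each other factor stays and acquires a shifted conjugate companion. If the factor has the label $(\theta',w')$, then by (\ref{conj}) the companion has the label $(\theta',w'')$, where
\begin{equation}\label{companion}
w''=w'-\varpi h\theta[w,w']w,\qquad\dep(w'',w')=2\dep(w,w')+1.
\end{equation}
If $\dep(w,w')\geq s$, then $g_{\theta',w''}(\varpi h')\equiv g_{\theta',w'}(\varpi h')\bmod\varpi^{s+2}$. In that case the companion also has the label $(\theta',w')$, and we \emph{merge} the two factors into one.

The factor $A_1$, together with everything merged into it, is the \emph{target}. It has the label $(N,e_1)$ and is never removed. Below, the word label refers to the other factors. The \emph{height} of a label is $\dep(w,e_1)=\ord w_2$.

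\emph{The first stage.} Remove the labels of $A_2,\dots,A_k$. Each removal applies an operator $\Delta_{h\tau}$ to the target, with
\begin{equation}\label{firstshifts}
\tau=NU/\xi_i,\qquad 2\leq i\leq k.
\end{equation}
All the remaining labels have height $0$.

\emph{The middle stages.} Suppose that all labels have height $m<s$. We claim that finitely many removals of labels of height $m$ lead to a system with no label of height $m$.

We first show, by downward induction on $j$, that for $m<j\leq s$ a $j$-ball of vectors of height $m$ can be emptied by finitely many removals of its own members. During such removals, companions of factors outside the ball stay outside it, by (\ref{companion}). If $j=s$, companions of members are merged, so each removal lowers the number of members. If $j<s$, the ball contains finitely many occupied $(j+1)$-balls, and we empty them one at a time. While one of them is being emptied, the companion of a member of another lies in that same $(j+1)$-ball, since $2j+1\geq j+1$. So no further $(j+1)$-ball inside our $j$-ball becomes occupied, and the process ends. Finally, we argue in the same way inside the $m$-ball of $e_1$, and empty all its $(m+1)$-balls except that of $e_1$. This proves the claim.

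Next we determine the labels which are left. Let $w$ be the vector being removed, so that $\ord w_2=m$. There are three cases.
\begin{itemize}
\item The companion of a label of height $m$ has height $m$, since (\ref{companion}) changes the second coordinate by a term of order at least $2m+1$.
\item The companion of the target has $\theta'=N$ and vector $w''=e_1+\varpi h\theta w_2w$. It has height $2m+1$. If $m\geq1$ then $\ord w_1=0$, so $\ord(w_1''-1)=m+1$.
\item If $w'$ has the properties just stated, so does its companion. Indeed $\dep(w,w')=m$. So (\ref{companion}) adds a term of order $2m+1$ to the second coordinate and, if $m\geq1$, a term of order $m+1$ to the first. There is no cancellation, because $h$ is a new variable.
\end{itemize}
Thus we pass from height $m$ to height $2m+1$, and the set of labels stays non-empty. We do this for $m=0,1,3,7,\dots,s-1$.

\emph{The last stage.} Now every label is $(N,w)$ with $\ord w_2=2s-1$ and $\ord(w_1-1)=s$. Modulo $\varpi^{s+2}$, the map $g_{N,w}(\varpi h)$ is the translation by $\varpi hNw_1^2$. We remove these labels, and all companions are merged. Each removal applies an operator $\Delta_{h\tau}$ to the target, with
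\begin{equation}\label{lastshifts}
\tau=NU+NU^{s+1}P.
\end{equation}
Here $P$ is a non-zero polynomial over $\Z_p$ in the variables of the earlier stages, and does not depend on $n$.

Let $R$ be the total number of removals. Iterating (\ref{cauchy}) gives
\begin{equation}\label{iterated}
\Big|\E_a\prod_iA_iB_i\Big|^{2^R}\leq\E_{\mathbf h}|\E_a\Delta_{h_1\tau_1}\cdots\Delta_{h_r\tau_r}A_1(a)|+O(q^{-\varepsilon/2}).
\end{equation}
Here $\mathbf h$ is the vector of all $R$ variables. We have renamed those of the first and last stages $h_1,\dots,h_r$, in their order of appearance, and $r\geq1$.

\emph{Genericity.} A non-zero polynomial over $\Z_p$ vanishes modulo $p^j$ on a proportion $O(p^{-cj})$ of all residues. So with probability $1-O(H^{-c})$ all the polynomials in (\ref{lastshifts}) satisfy $|P(\mathbf h)|_p\geq1/H$. We claim that then each $\tau=\tau_j$ satisfies
\begin{equation}\label{dioph}
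\tn{d\tau/q}\geq q^{3\kappa/2-1}\qquad(1\leq d\leq U^{1/2}).
\end{equation}
In the case (\ref{firstshifts}), let $y$ be an integer with $y\equiv d\tau\bmod q$. Then (\ref{liouville}) gives $U^{3/2}+|y|\gg q^{2\kappa}$, and hence $|y|\gg q^{2\kappa}$. In the case (\ref{lastshifts}), the fraction $dNP/(q/U^{s+1})$ is non-zero modulo one and has denominator $O(U)$. Also $dNU/q=o(1/U)$. Hence $\tn{d\tau/q}\gg1/U\gg q^{-1/6}$. As $\kappa\leq1/2$, this proves (\ref{dioph}).

Consider a sum $b=\sum\epsilon_jh_j\tau_j$, and let $j$ be the last index with $\epsilon_j\neq0$. None of the $\tau$'s in this sum depends on $h_j$. Fix all the other variables. Suppose that (\ref{generic}) fails for two values $h\neq h'$ of $h_j$, with multipliers $d,d'$. Then
$$\tn{dd'(h-h')\tau_j/q}\leq2q^{\sigma+\kappa-1},$$
which contradicts (\ref{dioph}) if $\sigma$ is small enough. So the tuple in (\ref{iterated}) is $\sigma$-generic with probability $1-O(H^{-c})$. The proposition follows after decreasing $\sigma$.
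\end{proof}

\section{The distribution of modular symbols modulo one}\label{modone}
Fix a Schwartz function $V$ whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. For a function $F$ on $\R/\Z$ put
$$P_LF(x)=\int_\R F(x+s/L)V(s)ds.$$
Proposition~\ref{elimination} will be applied to the dyadic pieces of one end of a geodesic. It is essential that the exponent in the next lemma does not depend on $\omega$.

\begin{lemma}\label{blocks}
Let $\lVert\omega\rVert\leq1$ and $F(x)=\Phi_\omega(\su(x)\sa(y))$. Let $F_*$ be either $P_{2L}F-P_LF$ with $L\leq1/y$, or $F-P_LF$ with $L=1/y$. Let $r\geq2$, and suppose that $Q,\alpha_1,\dots,\alpha_r$ satisfy the hypotheses of Proposition~\ref{shifted} with $1/L$ in place of $y$. Then
$$\int_0^1\prod_{j=1}^rF_*^{(j)}(x+\alpha_j)\,dx\ll Q^{-c},$$
where each $F_*^{(j)}$ is $F_*$ or $\overline{F_*}$. The constants do not depend on $\omega$, $y$ or $L$.
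\end{lemma}
\begin{proof}
We have $F_*(x)=\Psi(\su(x)\sa(1/L))$, where in the two cases
$$\Psi(g)=\int\Phi(g\su(s)\sa(Ly))V_1(s)ds,\qquad\Psi(g)=\Phi(g)-\int\Phi(g\su(s))V(s)ds,$$
with $V_1(s)=2V(2s)-V(s)$.

We claim that $\lip\Psi\ll1$. This is clear in the second case. In the first, differentiating in $g$ gives the derivatives of $\Phi$ along $\su$, $\sa$ and $\sv$. They are multiplied by polynomials in $s$, and by $(Ly)^{-1}$, $1$ and $Ly$ respectively. The last two terms are bounded. The derivative along $\su$, multiplied by $(Ly)^{-1}$, is the derivative in $s$, and we integrate by parts.

Write $\ms{\pi(\su(s))\Psi}{\Psi}=\int e(s\zeta)d\mathfrak m(\zeta)$. Let $\Pi(I)$ be the spectral projections of $\pi(\su(\cdot))$, so that $\mathfrak m(I)=\lVert\Pi(I)\Psi\rVert^2$. By construction $\mathfrak m$ is supported in $|\zeta|\geq1/2$. Let $I$ be an interval of small length $1/S$ in this region. The dilates $I_j=(1+4/S)^jI$, $0\leq j<J\leq S$, are disjoint. Conjugation by $\pi(\sa(t))$ dilates the projections, and $\lVert\pi(\sa(t))\Psi-\Psi\rVert\ll|\log t|$. Therefore
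$$\lVert\Pi(I)\Psi\rVert\leq\min_{j<J}\lVert\Pi(I_j)\Psi\rVert+O(J/S)\ll J^{-1/2}+J/S.$$
Taking $J\asymp S^{2/3}$ gives $\mathfrak m(I)\ll S^{-2/3}$. With the Fej\'er kernel as a majorant it follows that
\begin{equation}\label{wiener}
\frac1S\int_{-S}^S|\ms{\pi(\su(s))\Psi}{\Psi}|^2ds\ll S^{-2/3}.
\end{equation}

The function $\Psi_s(g)=\Psi(g\su(s))\overline{\Psi(g)}$ is $\G$-invariant, because the character cancels. For $|s|\leq S$ we have $\lip{\Psi_s}\ll S^2$. In the integral of the lemma, shift $x$ by $s/L$, average over $s\in[0,S]$, and apply Cauchy's inequality. The square of its modulus is at most
$$\frac1S\int_{-S}^S\Big|\int_0^1\prod_j\Psi_s^{(j)}(\su(x+\alpha_j)\sa(1/L))dx\Big|ds\ll S^{-2/3}+S^2Q^{-c},$$
by Proposition~\ref{shifted} and (\ref{wiener}). Take $S$ to be a small power of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonconstant}]
The tuples $(\omega_i)$ for which the function is constant form an additive group. After multiplying by an integer, it is therefore enough to exclude those with
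$$t_0/2\leq t\leq t_0,\qquad t=\max_i\lVert\omega_i\rVert.$$
After renumbering and replacing $a$ by $\xi_1a$, we may assume that $\lVert\omega_1\rVert=t$ and $\xi_1=1$.

Let $c_1,C_1$ be as in Lemma~\ref{coefficient} and $\delta$ as in Theorem~\ref{midpoints}. Put $K=4kC_1/c_1$, and fix $\varepsilon>0$ with $(2K+3)\varepsilon\leq\min(\delta,\kappa/2)$. The number $t_0$ will be chosen last. For now we require only $t_0\leq c_1$ and $2kC_1t_0^2\leq1/4$. Put $Y=q^\varepsilon$.

We cut the $i$-th geodesic at the heights $1/(qY)$ and $Y/q$. This gives
$$e(\ms{\xi_ia/q}{\omega_i})=B_i(a)M_i(a)A_i(a).$$
If $z(\xi_ia)=\G g$, the three factors are
$$e\Big(\int_{g0}^{g(i/Y)}\omega_i\Big),\qquad e\Big(\int_{g(i/Y)}^{g(iY)}\omega_i\Big),\qquad e\Big(\int_{g(iY)}^{g\infty}\omega_i\Big).$$
The map $\su(h)$ fixes $\infty$ and moves $iY$ a distance at most $|h|/Y$. The map $\sv(h)$ fixes $0$ and moves $i/Y$ a distance at most $|h|/Y$. So by (\ref{moves}), constant multiples of $A_i$ and $B_i$ satisfy the hypotheses of Proposition~\ref{elimination}. If the function in the theorem is constant, then so is $\prod_iA_iM_iB_i$. All factors have modulus one, and hence
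\begin{equation}\label{balance}
\Big|\E_a\prod_iA_i(a)B_i(a)\Big|=\Big|\E_a\prod_iM_i(a)\Big|.
\end{equation}

\emph{The middle parts.} As a function of $z(\xi_ia)\in X$, the factor $M_i$ has Lipschitz norm $O(Y)$ and mean $m_{\omega_i}(2\log Y)$. By Lemma~\ref{coefficient} this mean is at least $\frac14Y^{-2C_1t^2}$. Theorem~\ref{midpoints} has error $O(Yq^{-\delta})=O(Y^{-2})$ here, so
\begin{equation}\label{lower}
\Big|\E_a\prod_iM_i(a)\Big|\gg Y^{-2kC_1t^2}.
\end{equation}

\emph{The ends.} We have $A_1(a)=F(a/q)$, where $F(x)=\Phi_{\omega_1}(\su(x)\sa(y))$ and $y=Y/q$. Let $S$ be the power of two with $Y^K/2<S\leq Y^K$, and put $L_0=1/(Sy)$. Then $F$ is the sum of $P_{L_0}F$ and $O(\log q)$ functions $F_*$ as in Lemma~\ref{blocks}, with
$$q^{1-\kappa/2}\leq L_0\leq L\leq1/y.$$

First consider $P_{L_0}F$. The number $|P_{L_0}F(a/q)|^2$ is the value at $z(a)$ of
$$g\mapsto\Big|\int\Phi_{\omega_1}(g\sa(Y)\su(Ss))V(s)ds\Big|^2.$$
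This is a function on $X$ of Lipschitz norm $O(YS^2)$. We have $\dist(i,i+x)\geq2\log(1+|x|)-O(1)$, so by Lemma~\ref{coefficient} its mean is
$$\ll\iint|V(s)V(s')|(1+S|s-s'|)^{-2c_1t^2}ds\,ds'\ll S^{-2c_1t^2}.$$
By Theorem~\ref{midpoints} and Cauchy's inequality, the contribution of $P_{L_0}F$ to the left side of (\ref{balance}) is
$$\ll S^{-c_1t^2}+(YS^2q^{-\delta})^{1/2}\ll Y^{-4kC_1t^2}.$$

Next consider a piece $F_*$. Like $F$, it is bounded and has Lipschitz constant $O(1/y)$. So Proposition~\ref{elimination} applies with a constant multiple of $F_*(a/q)$ in place of $A_1$. Let $(b_1,\dots,b_r)$ be $\sigma$-generic. The corresponding average over $a$ is a Riemann sum of mesh $p^{m_0}/q$. It therefore differs by $O(1/Y)$ from an integral as in Lemma~\ref{blocks}, whose $2^r$ shifts are the subsums of the $b_j/q$. Since $q^{\kappa-1}\geq q^\sigma/L$, their differences are $(q^\sigma,1/L)$-minor. Hence the integral is $O(q^{-c\sigma})$.

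It follows that all the pieces $F_*$ together contribute $O(q^{-\delta'})$. Here $\delta'>0$ depends on $\varepsilon$, but not on $t_0$ or the $\omega_i$. Combining this with (\ref{balance}) and (\ref{lower}), we get
$$Y^{-2kC_1t^2}\ll Y^{-4kC_1t^2}+q^{-\delta'}.$$
Now choose $t_0$ so small that also $2kC_1t_0^2\varepsilon<\delta'$. The last inequality then fails for large $n$, uniformly in $t_0/2\leq t\leq t_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homology}]
We return to the original level $N$. The fractions $\xi_ia/q$ and $\xi_ia'/q$ have the same denominator, and their numerators are congruent modulo $\gcd(q,N)$. So they are equivalent under $\G_1(N)$, and the paths are closed. Integration identifies the character group of $H_1(X_1(N),\Z)^k$ with a compact quotient of $\cH^k$. The annihilator of our subgroup consists of the classes of those $(\omega_i)$ for which the function in Theorem~\ref{nonconstant} is constant. For $n\geq n_0$ its elements are thus at mutual distance at least $t_0$. Their number is therefore bounded, and it equals the index.
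\end{proof}

\section{Twisted $L$-values}\label{lvalues}
We pass from $L$-values to modular symbols by taking a trace, as Washington and Sinnott \cite{washington,sinnott} do for Dirichlet $L$-functions and He and Yan \cite{heyan} do for modular forms. The geometry of numbers then supplies the small forms needed in Theorem~\ref{nonconstant}.

Let $\xi_1=1,\xi_2,\dots,\xi_k$ represent $\mu_{p-1}/\{\pm1\}$. Their ratios are irrational. Fix $R\geq1$ and put $\mathbb K=K_f(\mu_{(p-1)p^R})$. Let $\psi$ be a character of $\mu_{p-1}$, with $\psi(-1)=\pm1$, and let $\zeta$ be a primitive $p^R$-th root of unity. Define
$$\Theta_{\psi,\zeta}(a)=\sum_{\xi\in\mu_{p-1}}\ \sum_{y\bmod p^R}\psi(\xi)\zeta^y\left[\frac{\xi a}q+\frac{\xi y}{p^R}\right]^\pm\in\mathcal O_{\mathbb K}.$$

\begin{prop}\label{content}
There are $B_0$ and $n_0$, depending only on $f$, its periods, $p$ and $R$, with the following property. If $n\geq n_0$, and a non-zero ideal $\mathfrak a\subset\mathcal O_{\mathbb K}$ contains $\Theta_{\psi,\zeta}(a)$ for all $a\equiv1\bmod p^R$, then the norm $\mathrm N\mathfrak a$ is at most $B_0$.
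\end{prop}
\begin{proof}
There are finitely many pairs $(\psi,\zeta)$, so we fix one. The terms with $\xi$ and $-\xi$ agree. Hence $\Theta_{\psi,\zeta}(a)=\sum_iS_i(\xi_ia/q)$, where
$$S_i(x)=2\psi(\xi_i)\sum_{y\bmod p^R}\zeta^y[x+\xi_iy/p^R]^\pm.$$
Let $N$ be $p^{2R}$ times the level of $f$. The translates $f(z+y/p^R)$ lie in $S_2(\G_1(N))$. So $S_i(x)=\ms x{\Omega_i}$ for some $\Omega_i\in\cH\otimes\C$.

We check that $\Omega_1\neq0$. Write $\zeta=e(b/p^R)$, with $p\nmid b$. If the holomorphic and antiholomorphic parts of $\Omega_1$ both vanish, then $a_m=0$ for all $m\equiv\pm b\bmod p^R$. This is a non-trivial linear relation among the twists of $f$ by the even characters modulo $p^R$. But a non-trivial self-twist of $f$ is the character of an imaginary quadratic field \cite{ribet}, and so is odd. These twists therefore have distinct systems of Hecke eigenvalues, and they are linearly independent.

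Let $(\omega^{(j)})$ be the basis of $\cH$ dual to a basis of $H_1(X_1(N),\Z)$. By the Manin--Drinfeld theorem \cite{manin,drinfeld}, the numbers $\ms x{\omega^{(j)}}$ are rational for all $x\in\Q$. Write $\Omega_i=\sum_jc_{ij}\omega^{(j)}$. The $c_{ij}$ are periods of $\Omega_i$, hence integral combinations of values of $S_i$, and so they lie in $\mathbb K$. For $\beta\in\mathbb K$ put
$$\omega_i=\sum_j\Tr_{\mathbb K/\Q}(\beta c_{ij})\,\omega^{(j)}\in\cH.$$
Then
$$\sum_i\ms{\xi_ia/q}{\omega_i}=\Tr_{\mathbb K/\Q}(\beta\,\Theta_{\psi,\zeta}(a)),$$
and this is an integer if $\beta\in\mathfrak a^{-1}$ and $a\equiv1\bmod p^R$.

By Minkowski's theorem there is a non-zero $\beta\in\mathfrak a^{-1}$ all of whose conjugates are $O((\mathrm N\mathfrak a)^{-1/[\mathbb K:\Q]})$. Some $c_{1j}$ is non-zero and the trace form is non-degenerate. So after multiplying $\beta$ by a member of a fixed integral basis, we have $\omega_1\neq0$. Theorem~\ref{nonconstant} now gives
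\[t_0<\max_i\lVert\omega_i\rVert\ll(\mathrm N\mathfrak a)^{-1/[\mathbb K:\Q]}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{precise}]
Let $\mathbb K_0=K_f(\mu_{(p-1)p})$, and choose $R$ with $p^{R-r}\geq[\mathbb K_0:\Q]$. Take an integer $B_0$ and $n_0\geq2R$ as in Proposition~\ref{content}, and put $B=B_0!$. Let $\lambda$ be the prime of $\mathbb K$ below $v$, and normalize $v$ so that $v(\mathbb K^\times)=\Z$. Since $\ell\neq p$, the extension $\mathbb K(\mu_{p^\infty})/\mathbb K$ is unramified at $\lambda$. So $v$ takes integer values on it.

Let $\chi$ have conductor $p^n$. Let $\psi$ be the restriction of $\bar\chi$ to $\mu_{p-1}$, and put $\zeta=\bar\chi(1+p^{n-R})$. Then $\zeta$ is a primitive $p^R$-th root of unity, and $\bar\chi(1+yp^{n-R})=\zeta^y$. Let $a\equiv1\bmod p^R$. By (\ref{birch}),
\begin{equation}\label{shiftedbirch}
\chi(a)\Lalg(f,\chi)=\sum_{b\bmod q}\bar\chi(b)[ab/q]^\pm.
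\end{equation}
The terms with $b\in\mu_{p-1}(1+p^{n-R}\Z_p)$ add up to $\Theta_{\psi,\zeta}(a)$. In each part of the theorem we isolate these terms.

(i) Let $\ell^{f_0}$ be the size of the residue field of $\mathbb K_0$ at $v$. Since $p\mid\ell^{f_0}-1$, we have
$$\ord_p(\ell^{f_0}-1)=\ord_p(\ell^{p-1}-1)+\ord_pf_0\leq R.$$
So $\mathbb K_\lambda$ contains exactly $p^R$ roots of unity of $p$-power order. The extension $\mathbb K_\lambda(\chi)/\mathbb K_\lambda$ has $p$-power degree. Its trace annihilates every $p$-power root of unity outside $\mu_{p^R}$. The trace of (\ref{shiftedbirch}) is therefore a power of $p$ times $\Theta_{\psi,\zeta}(a)$.

Suppose that $v(\Lalg(f,\chi))\geq m$ for an integer $m\geq0$. Then $\lambda^m$ contains all the $\Theta_{\psi,\zeta}(a)$, so $\mathrm N\lambda^m\leq B_0$. Hence $B\in\lambda^m$, that is, $m\leq v(B)$.

(ii) Sum (\ref{shiftedbirch}) over the $p^{n-R-1}$ characters with given $\psi$ and $\zeta$. They all have conductor $p^n$, and by orthogonality the sum is $p^{n-R-1}\Theta_{\psi,\zeta}(a)$. If $v(\Lalg(f,\chi))\geq m$ for all of them, we conclude as before that $m\leq v(B)$.
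\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
Fix $r$. Only finitely many primes divide $pB$ or the norm of one of the non-zero values $\Lalg(f,\chi)$ of conductor less than $p^{n_0}$. By Theorem~\ref{precise}(i), every other prime $\ell$ with $\ell^{p-1}\not\equiv1\bmod p^{r+1}$ has the required property. These primes have density $1-p^{-r}$, and $r$ is arbitrary.
\end{proof}

\end{document}
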